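\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The complex of partial bases over a polynomial ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

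\begin{abstract}
Let $k$ be an infinite field. We show that the complex of partial bases of $k[x_1,\ldots,x_d]^n$ is $(n-4)$-connected, regardless of the number of variables. As a consequence, $\SL_n(k[x_1,\ldots,x_d])$ and $\SL_n(k)$ have the same integral homology in degrees at most $n-3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a commutative ring. A family of vectors in $A^n$ is \textit{unimodular} if it is a basis of a direct summand, and the nonempty unimodular sets form a simplicial complex $\U_n(A)$. When $A=k[x_1,\ldots,x_d]$ for a field $k$, the Quillen--Suslin theorem \cite{Q76,S76} identifies these sets with the partial bases of $A^n$. The central result of this paper is Theorem \ref{connectivity}, according to which this complex is $(n-4)$-connected for every $d$ if $k$ is infinite. From it we obtain Corollary \ref{invariance}: the map
$$H_i(\SL_n(k);\Z)\longrightarrow H_i(\SL_n(k[x_1,\ldots,x_d]);\Z)$$
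is an isomorphism for $n\geq i+3$. The same holds for $\GL_n$ and for the unstable $K$-groups. This solves the analogue of Serre's problem for all the higher $K$-groups, over infinite fields. More generally, we prove connectivity and homological stability for polynomial rings over a Noetherian $k$-algebra $R$, in a range that depends only on $\dim R$.

Ranges independent of $d$ were known in the first two degrees. Suslin \cite{S77} proved that $\SL_n(k[x_1,\ldots,x_d])$ is generated by elementary matrices for $n\geq 3$, and Tulenbaev \cite{T} proved that the unstable $K_2$ of $k[x_1,\ldots,x_d]$ is $K_2(k)$ for $n\geq 5$. Both results hold over any field. In one variable, Knudson \cite{K} showed that the displayed map is an isomorphism for all $i$ and $n$ when $k$ is infinite. In two or more variables some lower bound on $n$ is necessary, by work of Cohn \cite{C} for $n=2$ and of Wendt \cite{W} for $n=3$.

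For $i\geq 3$, to our knowledge, every range available so far grows with $d$. Van der Kallen \cite{vdK} proved that $\U_n(k[x_1,\ldots,x_d])$ is $(n-d-2)$-connected, and the stability theorems of Nesterenko--Suslin \cite{NS} and Schlichting \cite{Sch} give the isomorphism for $n\geq i+d+1$. These theorems depend on the stable rank, which is exactly $d+1$ when $k=\mathbb{R}$ \cite{V}. The more recent stability theorem of Bernard, Miller and Sroka \cite{BMS} assumes that the complexes of partial bases are Cohen--Macaulay, and this is false for $d\geq 2$.

Our proof resembles the inductive scheme which Sadofschi Costa \cite{SC} used for the partial bases of a free group. He refines Quillen's fiber theorem to show that the homology in the critical degree is generated by classes of two kinds. Those of the first kind are lifted from a simpler poset and are handled by a known connectivity theorem. Those of the second kind are joins $\alpha*\beta$, and they vanish because $\beta$ bounds in a link, by induction. Our classes can be divided in a similar way. For us the simpler object is the complex of constant vectors, and the known theorem is van der Kallen's. Since we have no prior information on the fibers, we cannot invoke the fiber theorem, and most of the work consists in producing the joins algebraically.

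Section \ref{secConf} introduces configurations, which are maps from a fixed finite complex to $\U_n(A)$. Two of them are equivalent if one can be turned into the other by moving one vertex at a time.

Section \ref{secConstant} contains Theorem \ref{constant}, which says that configurations over a polynomial ring are equivalent to constant ones. The monic polynomials and the patching argument used there come from the solutions of Serre's problem (see \cite{Lam}). The local input is a general position argument on $\PP^1\times\PP^1$.

Section \ref{secJoins} shows that moving a vertex changes a cycle by a join, and gives a condition under which all these joins can be filled. Theorem \ref{connectivity} then follows in Section \ref{secMain} by induction on $n$. It is important that the fillings are chosen first and are then moved together with the cycle.

Section \ref{secHomology} derives the results on group homology, by the method of \cite{NS} and \cite{Sch}.

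\section{Configurations}\label{secConf}

\subsection{Definitions and notation}
All rings are commutative and $k$ is an infinite field. The residue field of a prime $\p$ is $\kappa(\p)$, and $\rk_\p$ is the rank of a matrix over $\kappa(\p)$. The unit ideal has infinite height.

In this section and the next, $K$ is a finite nonempty simplicial complex with vertex set $V$, whose simplices have at most $q$ vertices. We work with matrices whose columns are indexed by $V$, and we write $(r_1,\ldots,r_m)$ for the matrix with rows $r_j\in A^V$. If $M$ is such a matrix and $\sigma\in K$, let $M_\sigma$ be the submatrix formed by the columns in $\sigma$, and let $J_\sigma(M)$ be the ideal generated by its $|\sigma|\times|\sigma|$ minors. Put
$$J(M)=\bigcap_{\sigma\in K}J_\sigma(M).$$
A prime $\p$ contains $J(M)$ if and only if $\rk_\p M_\sigma<|\sigma|$ for some $\sigma$.

\begin{definition}
A \textit{configuration} of $K$ in $A^n$ is a matrix $\phi$ over $A$ with $n$ rows and $J(\phi)=A$. Two configurations are \textit{adjacent} if they differ in at most one column. They are \textit{equivalent}, written $\phi\sim\psi$, if they are joined by a finite chain of adjacent configurations.
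\end{definition}

Reading off the columns, a configuration is the same as a simplicial map $K\to\U_n(A)$ which is injective on each simplex. Ring homomorphisms and left multiplication by $\GL_n(A)$ preserve configurations and adjacency.

\begin{lemma}\label{row}
Let $\phi$ be a configuration, let $M$ be obtained from $\phi$ by deleting the $j$-th row, and let $h\in J(M)$. Adding an element of $hA^V$ to the $j$-th row of $\phi$ gives a configuration equivalent to $\phi$.
\end{lemma}
\begin{proof}
Let $\psi$ be the new matrix and $\p$ a prime. If $h\in\p$, then $\psi\equiv\phi$ modulo $\p$. If $h\notin\p$, then $\rk_\p M_\sigma=|\sigma|$ for all $\sigma$. In both cases $\rk_\p\psi_\sigma=|\sigma|$, so $\psi$ is a configuration. The same applies to the intermediate matrices obtained by changing the entries of the row one at a time.
\end{proof}

\subsection{General position}

\begin{definition}
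Let $C$ be a Noetherian $k$-algebra. A matrix $M$ over $C$ with $m$ rows is \textit{general} if
$$\rk_\p M_\sigma\geq\min(|\sigma|,\,m-\hgt\p)$$
for all primes $\p$ of $C$ and all $\sigma\in K$.
\end{definition}

This property depends only on $m$ and on the $k$-span of the rows. The matrix with no rows is general. For a general matrix we have
\begin{equation}\label{height}
\hgt J(M)\geq m-q+1.
\end{equation}

Let $E$ be a finite-dimensional $k$-vector space. We call a linear map $\ell\colon E\to C^V$ \textit{spanning} if its image spans $\kappa(\p)^\sigma$ for all $\p$ and $\sigma$. This holds if the image contains $k^V$. It also holds for the map $k^n\to C^V$, $u\mapsto u\phi$, when $\phi$ is a configuration. The next lemma is a standard kind of prime avoidance.

\begin{lemma}\label{general}
If $M$ is general and $\ell$ is spanning, then appending the row $\ell(u)$ to $M$ gives a general matrix for all $u$ outside a finite union of proper subspaces of $E$.
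\end{lemma}
\begin{proof}
The required inequality is automatic, except for the pairs $(\p,\sigma)$ with
$$\rk_\p M_\sigma=m-\hgt\p<|\sigma|.$$
For such a pair, call this rank $r$. Since $M$ is general, $M_\sigma$ has rank at least $r+1$ at every prime strictly contained in $\p$. Thus $\p$ is minimal over the ideal of $(r+1)\times(r+1)$ minors of $M_\sigma$. So there are finitely many such pairs. For each of them, we exclude the $u$ for which the image of $\ell(u)$ in $\kappa(\p)^\sigma$ lies in the row space of $M_\sigma$. These $u$ form a proper subspace, because $\ell$ is spanning.
\end{proof}

Since $k$ is infinite, we can always satisfy finitely many conditions of this kind at once, together with any nonempty Zariski open condition on $u$.

\section{Configurations can be made constant}\label{secConstant}

The goal of this section is Theorem \ref{constant}. We remove one variable at a time. First we arrange good leading coefficients in that variable, and then we work near each maximal ideal of the ring generated by the other variables.

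\subsection{Monic configurations}

\begin{definition}
Let $B$ be a $k$-algebra. A configuration $(r_1,\ldots,r_n)$ over $B[t]$ is \textit{monic} if
$$r_j=t^{N_j}\lambda_j+(\text{terms of lower degree in }t),$$
where $N_1<\cdots<N_n$, the $\lambda_j$ lie in $k^V$, and $(\lambda_j,\ldots,\lambda_n)$ is general over $k$ for every $j$.
\end{definition}

\begin{theorem}[{Suslin, see \cite[Chapter III, \S 3]{Lam}}]\label{monicthm}
Let $R$ be a Noetherian ring of Krull dimension $\delta$, let $d\geq1$, and let $\mathfrak a$ be an ideal of $A=R[x_1,\ldots,x_d]$ of height greater than $\delta$. Then there are new variables, $A=R[y_1,\ldots,y_{d-1},t]$, such that $\mathfrak a$ contains a polynomial which is monic in $t$.
\end{theorem}

\begin{proposition}\label{makemonic}
Let $R$ be a Noetherian $k$-algebra of dimension $\delta$ and let $A=R[x_1,\ldots,x_d]$, with $d\geq1$. Let $\phi$ be a configuration of $K$ in $A^n$, where $n\geq q+\delta+1$. Then we can write $A=B[t]$, with $B$ a polynomial ring in $d-1$ variables over $R$, so that $u\phi$ is equivalent to a monic configuration for some $u\in\GL_n(k)$.
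\end{proposition}
\begin{proof}
By Lemma \ref{general} we can choose the rows of $u\in\GL_n(k)$, from the last to the first, so that $u\phi=(r_1,\ldots,r_n)$ has $(r_j,\ldots,r_n)$ general over $A$ for every $j$. By the same lemma we can choose $\lambda_1,\ldots,\lambda_n\in k^V$, in this order, so that:
\begin{itemize}
\item $(\lambda_1,\ldots,\lambda_l,r_{j+1},\ldots,r_n)$ is general over $A$ whenever $l<j\leq n$;
\item every subfamily of $\lambda_1,\ldots,\lambda_n$ is general over $k$.
\end{itemize}
Let $M_j=(\lambda_1,\ldots,\lambda_{j-1},r_{j+1},\ldots,r_n)$. It has $n-1$ rows, so \eqref{height} gives $\hgt J(M_j)\geq n-q>\delta$. By Theorem \ref{monicthm} we can write $A=B[t]$ so that $\bigcap_jJ(M_j)$ contains a polynomial $f$ monic in $t$. From now on degrees are taken in $t$.

For every $j$ and $\sigma$ fix an expression
$$f=\sum_I a_I\Delta_I,$$
where $I$ runs over the subsets of $\{1,\ldots,n\}\setminus\{j\}$ of size $|\sigma|$, and $\Delta_I$ is the corresponding minor of $(M_j)_\sigma$. Let $e\geq0$ bound the degrees of all the $a_I$ in all these expressions, and of all the entries of $u\phi$.

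We construct monic polynomials $h_1,\ldots,h_n$ with $(q+1)e<\deg h_1<\cdots<\deg h_n$ and $h_j\in J(M_j')$, where
$$M_j'=(r_1+h_1\lambda_1,\ldots,r_{j-1}+h_{j-1}\lambda_{j-1},r_{j+1},\ldots,r_n).$$
Suppose that $h_1,\ldots,h_{j-1}$ are given, and fix $\sigma$. Put $h=h_1\cdots h_{j-1}$, and let $h_I$ be the product of the $h_l$ with $l\in I$ and $l<j$. By multilinearity, the minor of $(M_j')_\sigma$ with rows $I$ is
$$\Delta_I'=h_I\Delta_I+\sum_{I'}h_{I'}D_{I,I'},$$
where $I'$ runs over the proper subsets of $I\cap\{1,\ldots,j-1\}$ and $\deg D_{I,I'}\leq qe$. Therefore
$$\sum_I a_I\,\frac{h}{h_I}\,\Delta_I'=hf+\sum_{I,I'}a_I\,\frac{h\,h_{I'}}{h_I}\,D_{I,I'}.$$
Each term of the last sum has degree at most $(q+1)e+\deg h-\deg h_1<\deg h$. So the left hand side is a monic element of $J_\sigma(M_j')$. We define $h_j$ as the product of these elements over all $\sigma$, multiplied by a large power of $t$.

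By Lemma \ref{row} we may replace $r_j$ by $r_j+h_j\lambda_j$ for $j=1,\ldots,n$ in turn. The result is a monic configuration.
\end{proof}

\subsection{The local problem}
Let $B$ be a $k$-algebra, fix $N\geq0$, and let $\psi$ be a matrix over $B[t]$ with $n$ rows and entries of degree at most $N$. For $W\subseteq V$, let $\psi_W(t,t')$ be obtained from $\psi$ by replacing $t$ with a new variable $t'$ in the columns that belong to $W$. Homogenize each column in degree $N$ with respect to its own variable. The minors of the resulting matrix are bihomogeneous, so we get a closed subset
$$Z(\psi)\subseteq\PP^1_B\times_B\PP^1_B,$$
consisting of the points at which $(\psi_W)_\sigma$ has rank less than $|\sigma|$ for some $W\subseteq V$ and $\sigma\in K$. Its formation commutes with base change. Let $P_N\subseteq k[t]$ be the space of polynomials of degree at most $N$.

\begin{lemma}\label{twopoints}
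If $n\geq q+2$, there is a nonzero polynomial function $F$ on $(P_N^V)^n$ such that $Z(\rho)=\varnothing$ whenever $F(\rho)\neq0$.
\end{lemma}
\begin{proof}
Regard $(P_N^V)^n$ as an affine space $\mathbb A$ over $k$. Fix $W$, $\sigma$ and a geometric point of $\PP^1\times\PP^1$. Evaluating $(\rho_W)_\sigma$ at this point defines a linear map from $\mathbb A$ to the space of $n\times|\sigma|$ matrices. It is surjective, since different entries depend on different coordinates of $\mathbb A$. The matrices of rank less than $|\sigma|$ have codimension $n-|\sigma|+1\geq3$. Hence
$$\{(\rho,z): z\in Z(\rho)\}\subseteq\mathbb A\times\PP^1\times\PP^1$$
has dimension at most $\dim\mathbb A-1$, and its projection to $\mathbb A$ is not dense.
\end{proof}

\begin{lemma}\label{local}
Let $\phi$ be a monic configuration in $B[t]^n$, with $n\geq q+2$, and put $N=N_n$. Let $\m$ be a maximal ideal of $B$. Then there are $u\in\GL_n(k)$ and $\psi\sim u\phi$, with entries of degree at most $N$, such that no point of $Z(\psi)$ lies over $\m$.
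\end{lemma}
\begin{proof}
Let $\kappa=B/\m$, and denote reduction modulo $\m$ by a bar. Use Lemma \ref{general} over $\kappa[t]$ to choose the rows $u_n,\ldots,u_1$ of $u$ so that each $(u_j\bar\phi,\ldots,u_n\bar\phi)$ is general. Avoiding one more hyperplane at each step, we can also make the lower right principal minors of $u$ nonzero. By scaling rows and subtracting multiples of later rows from earlier ones, we may then assume that $u$ is lower triangular with ones on the diagonal. These operations preserve the span of $u_j,\ldots,u_n$ for every $j$. Since $N_1<\cdots<N_n$, the rows of $u\phi=(r_1,\ldots,r_n)$ still have leading terms $t^{N_j}\lambda_j$.

Next we choose rows $\rho_1,\ldots,\rho_n\in P_N^V$, in this order. Write $\mu_l\in k^V$ for the coefficient of $t^N$ in $\rho_l$, and let $F$ be as in Lemma \ref{twopoints}. When choosing $\rho_l$ we require that:
\begin{itemize}
\item[(a)] $(\rho_1,\ldots,\rho_l,\bar r_{j+1},\ldots,\bar r_n)$ is general over $\kappa[t]$ for $l<j\leq n$;
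\item[(b)] $(\mu_1,\ldots,\mu_l,\lambda_{j+1},\ldots,\lambda_n)$ is general over $k$ for $l<j\leq n$;
\item[(c)] $F(\rho_1,\ldots,\rho_l,-)$ is not identically zero.
\end{itemize}
This is possible by Lemma \ref{general}, since (c) is a nonempty open condition on $\rho_l$. The matrix $\rho=(\rho_1,\ldots,\rho_n)$ then has $Z(\rho)=\varnothing$.

We now replace $r_1,\ldots,r_n$ in turn by rows $r_j'$ of degree at most $N$ with $\bar r_j'=\rho_j$, without leaving the equivalence class of $u\phi$. Suppose that this has been done for the first $j-1$ rows. Let
$$M=(r_1',\ldots,r_{j-1}',r_{j+1},\ldots,r_n)$$
and fix $\sigma\in K$. By (b), the matrix $(\mu_1,\ldots,\mu_{j-1},\lambda_{j+1},\ldots,\lambda_n)_\sigma$ has a nonzero minor of size $|\sigma|$. The corresponding minor of $M_\sigma$ is a polynomial whose leading coefficient is not in $\m$. Thus
$$B_\m[t]/J_\sigma(M)B_\m[t]$$
is a finitely generated $B_\m$-module. By (a) and \eqref{height}, the ideal $J(\bar M)\subseteq\kappa[t]$ has height at least $n-q\geq2$, so it is the unit ideal. By Nakayama's lemma the displayed module is zero, and hence $J_\sigma(M)$ meets $B\setminus\m$.

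Taking a product over all $\sigma$ and multiplying by an inverse modulo $\m$, we find $a\in J(M)\cap B$ with $\bar a=1$. Lemma \ref{row} allows us to replace $r_j$ by $r_j'=r_j+a(\rho_j-r_j)$.

At the end we have a configuration $\psi$ with $\bar\psi=\rho$. The fiber of $Z(\psi)$ over $\m$ is a base change of $Z(\rho)$, so it is empty.
\end{proof}

\subsection{Patching}
If $\phi$ is a configuration over $B[t]$ and $b\in B[t]$, we write $\phi(b)$ for the configuration obtained by substituting $b$ for $t$.

\begin{proposition}\label{patch}
If $\phi$ is a monic configuration in $B[t]^n$ and $n\geq q+2$, then $\phi\sim\phi(0)$.
\end{proposition}
\begin{proof}
Let $Q(\phi)$ be the set of $a\in B$ such that $\phi(b)\sim\phi(b')$ for all $b,b'\in B[t]$ with $b-b'\in aB[t]$. It contains $0$ and is closed under multiplication by $B$. It is closed under addition because, if $b-b'=(a+a')y$, we can pass through $\phi(b-ay)$. So $Q(\phi)$ is an ideal. It does not change if we replace $\phi$ by an equivalent configuration or multiply $\phi$ by an element of $\GL_n(k)$.

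Let $\m$ be a maximal ideal of $B$ and take $\psi$ as in Lemma \ref{local}. The projection $\PP^1_B\times_B\PP^1_B\to\Spec B$ is a closed map. So there is $a\in B\setminus\m$ which belongs to every prime in the image of $Z(\psi)$.

Suppose that $b-b'\in aB[t]$. We claim that $\psi_W(b,b')$ is a configuration for every $W\subseteq V$. Let $\p$ be a prime of $B[t]$. If $a\in\p$, the matrix is congruent to the configuration $\psi(b)$ modulo $\p$. If $a\notin\p$, then $(b,b')$ determines a $\kappa(\p)$-point of $\PP^1_B\times_B\PP^1_B$ over $\p\cap B$, and this point is not in $Z(\psi)$. In both cases the columns in any simplex are independent over $\kappa(\p)$, which proves the claim.

Enlarging $W$ from $\varnothing$ to $V$ one vertex at a time, we get $\psi(b)\sim\psi(b')$. Hence $a\in Q(\psi)=Q(\phi)$. Since $\m$ was arbitrary, $1\in Q(\phi)$. Now take $b=t$ and $b'=0$.
\end{proof}

\begin{theorem}\label{constant}
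Let $R$ be a Noetherian $k$-algebra of dimension $\delta$ and let $A=R[x_1,\ldots,x_d]$. If $n\geq q+\max(2,\delta+1)$, every configuration of $K$ in $A^n$ is equivalent to a configuration in $R^n$.
\end{theorem}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. By Proposition \ref{makemonic} we have $A=B[t]$ and $u\phi\sim\psi$ with $\psi$ monic. By Proposition \ref{patch}, $\phi\sim u^{-1}\psi(0)$. The latter is a configuration over $B$, which has $d-1$ variables.
\end{proof}

\section{Filling the joins}\label{secJoins}

Suppose that $\phi$ and $\psi$ are configurations of $K$ which differ only at $v$. Write a cycle of $K$ as $z=v*\beta+z_0$, where $z_0$ does not involve $v$. Then $\beta$ is a reduced cycle of $\lk(v,K)$, and
$$\phi_*z-\psi_*z=\alpha*\phi_*\beta,\qquad\alpha=[\phi(v)]-[\psi(v)].$$
So Theorem \ref{constant} expresses a cycle of $\U_n(A)$ as a cycle of $\U_n(R)$ plus a sum of joins. This plays the role of the explicit basis in \cite[\S4]{SC}. As in \cite[\S5]{SC}, if $\beta$ is the boundary of a chain $\omega$ in $\lk(v,K)$, then the join is the boundary of $\pm\alpha*\phi_*\omega$. This condition concerns only $K$, so it persists along a chain of adjacent configurations. We shall use the homotopical form of this argument.

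\begin{definition}
Let $L$ be a subcomplex of $K$. We say that $K$ \textit{fills the links of $L$} if, for every vertex $v$ of $L$, the inclusion $\lk(v,L)\to\lk(v,K)$ extends continuously to the cone on $\lk(v,L)$. The cone on the empty space is a point.
\end{definition}

\begin{lemma}\label{fill}
If $K$ fills the links of $L$ and $\phi\sim\psi$ are configurations of $K$ in $A^n$, then $\phi|_L$ and $\psi|_L$ are homotopic maps to $\U_n(A)$.
\end{lemma}
\begin{proof}
We may assume that $\phi$ and $\psi$ differ only at a vertex $v$, and that $v\in L$. Define $g\colon L\to K$ to be the given extension $\st(v,L)\to\lk(v,K)$ on the closed star of $v$, and the inclusion elsewhere. Since $\st(v,K)$ is contractible, $g$ is homotopic to the inclusion. The image of $g$ lies in the subcomplex spanned by the vertices other than $v$, on which $\phi$ and $\psi$ agree. Hence $\phi|_L\simeq\phi g=\psi g\simeq\psi|_L$.
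\end{proof}

\section[The complex is highly connected]{$\U_n(A)$ is highly connected}\label{secMain}

For the rest of the paper, $R$ is a Noetherian $k$-algebra of finite Krull dimension $\delta$, and
$$A=R[x_1,\ldots,x_d],\qquad c=\max(4,\delta+3).$$
We need three known results.

\begin{theorem}[{van der Kallen, \cite[Theorem 2.6]{vdK}}]\label{vdk}
The complex $\U_n(R)$ is $(n-\delta-2)$-connected.
\end{theorem}

Van der Kallen works with the poset of ordered unimodular sequences. A total order on the vertices exhibits the face poset of $\U_n(R)$ as a retract of that poset.

\begin{theorem}[{Suslin, \cite[\S2]{S77}}]\label{transitive}
If $r\geq\max(3,\delta+2)=c-1$, the group generated by the elementary matrices acts transitively on the unimodular vectors of $A^r$.
\end{theorem}

Applying this to one vector after another, we see that every unimodular sequence in $A^n$ of length at most $n-c+2$ extends to a basis.

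A complex is \textit{weakly Cohen--Macaulay of dimension $m$} if it is $(m-1)$-connected and the link of every simplex with $p$ vertices is $(m-1-p)$-connected. Here $(-1)$-connected means nonempty, and lower connectivity is no condition. A \textit{complete join complex} over $X$ is obtained by replacing each vertex of $X$ with a nonempty set of vertices, and each simplex with the join of the corresponding sets.

\begin{proposition}[{Hatcher--Wahl, \cite[Proposition 3.5]{HW}}]\label{hw}
If $X$ is weakly Cohen--Macaulay of dimension $m$, so is every complete join complex over $X$.
\end{proposition}

\begin{theorem}\label{connectivity}
The complex $\U_n(A)$ is weakly Cohen--Macaulay of dimension $n-c+1$. In particular, $\U_n(k[x_1,\ldots,x_d])$ is $(n-4)$-connected for every $d$.
\end{theorem}
\begin{proof}
We use induction on $n$. There is nothing to prove if $n<c-1$.

Let $\sigma$ be a simplex with $p\geq1$ vertices. We must show that its link is $(n-c-p)$-connected, so we may assume that $p\leq n-c+1$. Then $\sigma$ is part of a basis and $A^n/\langle\sigma\rangle\cong A^{n-p}$. A set of vectors is a simplex of the link exactly when its members map to a unimodular family in this quotient. Thus the link is a complete join complex over $\U_{n-p}(A)$. It is $(n-c-p)$-connected by induction and Proposition \ref{hw}.

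Put $i=n-c$. The complex $\U_n(A)$ is nonempty, so it remains to show, for $i\geq0$, that the inclusion of a finite nonempty subcomplex $L$ of dimension at most $i$ is null-homotopic. Let $v$ be a vertex of $L$. The complex $\lk(v,L)$ has dimension at most $i-1$, and we have just seen that $\lk(v,\U_n(A))$ is $(i-1)$-connected. So the inclusion of the former extends to a map from its cone to a finite subcomplex $D_v\subseteq\lk(v,\U_n(A))$ of dimension at most $i$. Let
$$K=L\cup\bigcup_{v\in L}v*D_v\subseteq\U_n(A).$$
Then $K$ is finite and fills the links of $L$. Its simplices have at most $q=i+2$ vertices, and
$$n-q=c-2=\max(2,\delta+1).$$
By Theorem \ref{constant}, the inclusion $K\to\U_n(A)$ is equivalent to a configuration in $R^n$. By Lemma \ref{fill}, the inclusion of $L$ is homotopic to a map which factors through $\U_n(R)$. Since $i\leq n-\delta-2$, that map is null-homotopic by Theorem \ref{vdk}.
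\end{proof}

\section[The homology stabilizes]{The homology of $\SL_n(A)$ stabilizes}\label{secHomology}

Homology has integer coefficients unless others are indicated. Let $\Lambda=\Z[A^\times]$, on which $\GL_n(A)$ acts through the determinant. For $r\geq1$, let $G_{p,r}\leq\GL_{p+r}(A)$ be the subgroup which fixes each of the first $p$ basis vectors. By Shapiro's lemma, the $\Lambda$-module $H_j(G_{p,r};\Lambda)$ is the homology of $G_{p,r}\cap\SL_{p+r}(A)$. The following result holds for every algebra over an infinite field.

\begin{theorem}[{Schlichting, \cite[\S2]{Sch}}]\label{affine}
Given $n$, there is $s\in\Lambda$ such that the natural map
$$H_j(\SL_r(A))\to s^{-1}H_j(G_{p,r};\Lambda)$$
is an isomorphism for all $p\geq0$, $1\leq r\leq n$ and $j\leq n$.
\end{theorem}

Schlichting's element depends on an exponent which must be divisible by $r$. Taking this exponent to be $n!$ covers all $r\leq n$ at once.

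\begin{theorem}\label{stability}
For $i\leq n-c+1$ we have
$$H_i(\SL_n(A),\SL_{n-1}(A))=0\quad\text{and}\quad H_i(\GL_n(A),\GL_{n-1}(A))=0.$$
\end{theorem}
\begin{proof}
Put $m=n-c+2$. We may assume that $m\geq1$. For $0\leq p\leq m$, let $C_p(n)$ be the free abelian group on the ordered unimodular sequences of length $p$ in $A^n$. These groups form a complex $C(n)$, whose differential is the alternating sum of the deletions. For a weakly Cohen--Macaulay complex of dimension $m-1$, the semisimplicial set of ordered simplices is $(m-2)$-connected \cite[Proposition 2.14]{RW}. So Theorem \ref{connectivity} gives $H_p(C(n))=0$ for $p<m$. It follows that the localized total bar complex
$$T(n)=s^{-1}C_*(\GL_n(A);\Lambda\otimes C(n))$$
has no homology in degrees less than $m$.

Filter $T(n)$ by $p$. By Theorem \ref{transitive}, $\GL_n(A)$ is transitive on the basis of $C_p(n)$. So the homology of the $p$-th graded piece in total degree $p+j$ is $s^{-1}H_j(G_{p,n-p};\Lambda)$. For $j\leq n$ this is $H_j(\SL_{n-p}(A))$, by Theorem \ref{affine}. In particular, the subcomplex $T_1$ given by $p\leq1$ satisfies
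$$H_i(T_1)\cong H_i(\SL_n(A),\SL_{n-1}(A))\qquad(i\leq n).$$
If $m=1$ then $T_1=T(n)$, and the assertion for $\SL_n$ follows.

Suppose that $m\geq2$. Let $\GL_{n-2}(A)$ act on the last $n-2$ coordinates, and consider the cycle
$$z=(e_1,e_1+e_2)+(e_1+e_2,e_2)-(e_1,e_2).$$
Concatenation with $z$ is a $\GL_{n-2}(A)$-equivariant chain map $C(n-2)\to C(n)$ of degree $2$. It induces a map $T(n-2)\to T(n)$ which raises degree and filtration by $2$. The three sequences in $z$ differ by elements of $\SL_2(\Z)$, and these centralize $\GL_{n-2}(A)$. So the three sequences induce the same map on the homology of each graded piece. For $p\geq2$ and $j\leq n$ this map is the identity of $H_j(\SL_{n-p}(A))$.

The coefficients of $z$ add up to $1$. Hence the composite $T(n-2)\to T(n)\to T(n)/T_1$ induces an isomorphism onto $H_l(T(n)/T_1)$ for $l\leq n$. For $i<m$, the first map in the exact sequence
$$H_{i+1}(T(n))\to H_{i+1}(T(n)/T_1)\to H_i(T_1)\to H_i(T(n))=0$$
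is therefore surjective, and $H_i(T_1)=0$.

The assertion for $\GL_n$ follows from the relative Hochschild--Serre spectral sequence of the determinant.
\end{proof}

\begin{remark}
The constant $4$ in Theorem \ref{connectivity} cannot be lowered to $2$, since Cohn's non-elementary matrix \cite{C} shows that $\U_2(k[x,y])$ is disconnected. We do not know if it can be lowered to $3$. The infinite field is needed for general position and for Theorem \ref{affine}, so our results do not cover polynomial rings over $\Z$ or over a finite field.
\end{remark}

\begin{corollary}\label{invariance}
Suppose that $R$ is regular. For $n\geq i+\max(3,\delta+2)$ and every $d$, the map
$$H_i(\SL_n(R))\to H_i(\SL_n(R[x_1,\ldots,x_d]))$$
is an isomorphism, and so is the corresponding map for $\GL_n$. For $R=k$ the range is $n\geq i+3$, and moreover
$$\pi_i\big(B\SL_n(k[x_1,\ldots,x_d])^+\big)\cong K_i(k)\qquad\text{for }2\leq i\leq n-3.$$
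\end{corollary}
\begin{proof}
By Theorem \ref{stability}, $H_l(\SL(A),\SL_n(A))=0$ for $l\leq n-c+2$. So $H_i(\SL_n(A))\cong H_i(\SL(A))$ for $n\geq i+c-1$. The same holds for $\GL_n$, and for $R$ in place of $A$. Since $R$ is regular, $A^\times=R^\times$ and $B\GL(R)^+\to B\GL(A)^+$ is a homotopy equivalence \cite{Q73}. Thus $R\to A$ induces isomorphisms on the homology of $\GL$ and of $\SL$, which proves the statements about homology.

Now let $R=k$. The group $\SL_n(A)$ is perfect for $n\geq3$ \cite{S77}. So $B\SL_n(A)^+\to B\SL(A)^+$ is a map of simply connected spaces whose relative homology vanishes in degrees at most $n-2$. By the Hurewicz theorem it induces isomorphisms on $\pi_i$ for $i\leq n-3$. For $i\geq2$ we have $\pi_i(B\SL(A)^+)=K_i(A)\cong K_i(k)$.
\end{proof}

\end{document}
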